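\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathcal P}
\newcommand{\SL}{\operatorname{SL}}
\setlist[enumerate]{label=\textup{(\roman*)}}

\title{The word problem for three-relator groups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
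We prove that every finitely presented group embeds in a group with two generators and three defining relations. Hence there is a three-relator group with undecidable word problem, and even one that contains every finitely presented group. Borisov's example of 1969 has twelve relators. One-relator groups have decidable word problem, so only the case of two relators remains open.

The proof does not simulate a machine. It compresses an arbitrary presentation, using two commuting conjugate subgroups to make one relator do the work of two.

We also show that finiteness is undecidable for presentations with two generators and three relators, and that triviality is undecidable with two generators and four relators. It follows that no algorithm recognizes the $4$-manifold $(S^2\times S^2)\#(S^2\times S^2)$ up to homeomorphism.
\end{abstract}

\section{Introduction}

In 1932 Magnus solved the word problem for every group with one defining relation \cite{Mag32}. Novikov and Boone later constructed finitely presented groups in which it cannot be solved \cite{Nov55,Boo59}. These theorems leave a basic question: how many relations does undecidability require?

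For semigroups, Matiyasevich showed in 1967 that three suffice \cite{Mat67}. Starting from his work, Borisov obtained a group with twelve relators \cite{Bor69}. That bound stood for more than fifty years, and it still determines the size of other undecidable examples (see \cite[Section~6]{GL26}). A recent preprint of Kegel, Li and Ren lowers it to nine \cite{KLR26}.\footnote{The figures attributed to \cite{KLR26} are quoted from memory. No proof below depends on them.} Whether two relators suffice is Problem~9.29 of the Kourovka Notebook \cite{Kou}.

Our starting point is Carvalho's proof that the Post Correspondence Problem for free groups is undecidable \cite{Car26}. He uses it to bring several undecidable matrix problems down from dimension nine to dimensions four and five. Here we ask how small an undecidable instance of the word problem itself can be. Our method is independent of his. The main result is an embedding theorem, in which $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$.

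\begin{thmA}
Every finitely presented group embeds in a group of the form
\[
\langle\, a,t \mid [a,a^t]=1,\ \ t^4=u,\ \ v=1\,\rangle,
\]
where $u$ and $v$ are words in $a$ and $t$.
\end{thmA}

\paragraph{Universal groups and the word problem.}
Higman proved that a single finitely presented group contains all finitely generated recursively presented groups \cite{Hig61}. Boone and Collins obtained such a group with $26$ relators \cite{BC74}, and Valiev lowered this number further \cite{Val77}. Theorem~A gives the same bound for universality as for undecidability.

\begin{thmB}
There is a group with two generators and three relators that contains every finitely generated recursively presented group. Its word problem is undecidable.
\end{thmB}

By Magnus's theorem, the least number of relators of a group with undecidable word problem is therefore two or three. We do not decide which.

\paragraph{Recognizing groups and manifolds.}
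The construction also gives a version of the Adian--Rabin theorem \cite{Adi57,Rab58} for very small presentations.

\begin{thmC}
The following problems are undecidable.
\begin{enumerate}
\item Given a presentation with two generators and three relators, decide whether the group is finite. This remains undecidable under the promise that the group is either infinite or cyclic of order four.
\item Given a presentation with two generators and four relators, decide whether the group is trivial.
\end{enumerate}
\end{thmC}

In particular, the isomorphism problem for three-relator groups is undecidable.

Markov showed that, for some $k$, no algorithm recognizes the connected sum $\#_k(S^2\times S^2)$ among closed $4$-manifolds \cite{Mar58}. The case $k=0$ is the recognition problem for the $4$-sphere. Gordon obtained $k=12$ \cite{Gor22}, Tancer obtained $k=9$ \cite{Tan23}, and \cite{KLR26} gives $k=7$.

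\begin{thmD}
Let $k\geq2$. No algorithm decides whether a given closed triangulated $4$-manifold is homeomorphic to $\#_k(S^2\times S^2)$.
\end{thmD}

\paragraph{Outline of the proof of the main result.}
Suppose that $a$ commutes with $a^t$ and that $t^4=1$. Then the subgroups
\[
A=\langle a,a^{t^2}\rangle,\qquad B=\langle a^t,a^{t^3}\rangle
\]
commute, and $t$ interchanges them. Consider one further relation $\rho\sigma=1$, with $\rho\in A$ and $\sigma\in B$. It makes $\rho$ central in $A$ and $\sigma$ central in $B$. Conjugation by $t$ moves the second conclusion into $A$. So one relator imposes two arbitrary relations on $A$, modulo its centre.

We repeat this step. Small cancellation theory returns the presentation to the required shape after each round. The centre does no harm, because we first embed the given group in an acyclic group, and an acyclic group lifts through every central extension.

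A single element of order four can be reused from one round to the next. Apart from its defining relation, a round replaces $k$ relators by $\lceil k/2\rceil+1$. We thus arrive at three relators and one relation of the form $c^4=1$.

A last round removes the torsion relation. We replace $t^4=1$ by $t^4=u$, where $u$ is a word in $a$ and its two neighbours $a^t$ and $a^{t^{-1}}$. Such a word commutes with $a$, so $t^4$ is central. The subgroups $A$ and $B$ still commute, and $u$ is free to carry two of the four relations.

Merging relators that lie in commuting subgroups is a familiar device in short presentations of finite simple groups and of direct powers \cite{GKKL08,Bri18}. The small cancellation lemmas below are variants of standard ones \cite[Chapter~V]{LS77}. To our knowledge, the iteration and the last round are new.

Section~2 collects the tools. Section~3 constructs one round, and Section~4 proves Theorems~A and~B. Section~5 proves Theorem~C and returns to the problems of \cite{Car26}. Section~6 proves Theorem~D.

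\section{Preliminaries and notation}

We write $Z(G)$ for the centre of a group $G$. For a word $\rho$, we write $e(\rho)$ for the sum of all its exponents, and we call $\rho$ \emph{odd} if $e(\rho)$ is odd.

\subsection{Small cancellation over free products}

Let $r_1,\dots,r_n$ be cyclically reduced elements of a free product $X*Y$, each with more than six syllables. Suppose that their symmetrized closure satisfies $C'(1/6)$, so that every piece of a relator has less than one sixth of its syllable length. Then $X$ and $Y$ embed in the quotient of $X*Y$ by $r_1,\dots,r_n$ \cite[Chapter~V, Section~9]{LS77}.

The \emph{interior} of a piece is obtained by deleting its first and last syllables. To check the condition, we use only that a nonempty interior occurs at two different places in the cyclic words $r_i^{\pm1}$.

\begin{lemma}\label{lem:words}
Given $n$, one can compute words $w_1,\dots,w_n$ in two letters $b,b'$ with the following property. Let $G$ be a group, let $c\in G$ have order four, and let $g_1,\dots,g_n\in G$. Then $G$ embeds in a group containing an element $s$ such that
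\[
s^2=1\qquad\text{and}\qquad w_i(c,c^s)=g_i\quad(1\leq i\leq n).
\]
\end{lemma}

\begin{proof}
Replace $G$ by $G*\langle f\rangle$, where $f$ has infinite order. Put $h_i=g_if$ for $i\leq n$, and $h_{n+1}=f^{-1}$. No $h_i$ lies in $\langle c\rangle$. For $1\leq i\leq n+1$, define
\[
v_i=\prod_{j=100i+1}^{100i+100} b\,b'^2\,(b^2b'^2)^j ,
\]
and put $w_i=v_iv_{n+1}$ for $i\leq n$. It suffices to solve the equations $v_i(c,c^s)=h_i$.

In $G*\langle s\mid s^2\rangle$, consider the cyclically reduced elements
\[
r_i=h_i^{-1}v_i(c,c^s)=h_i^{-1}\prod_{j=100i+1}^{100i+100} c\,s\,(c^2s)^{2j+1}.
\]
Call a $G$-syllable a \emph{marker} if it differs from $c^2$. The markers of $r_i$ all equal $c$, except for the first, which is $h_i^{-1}c\notin\langle c\rangle$.

Take a subword of one of the cyclic words $r_i^{\pm1}$ that runs from a marker to the next marker. The number of syllables $c^2$ in it determines $j$, and hence $i$. Its two markers determine whether it lies in $r_i$ or in $r_i^{-1}$. Indeed, in $r_i$ at least one of them is $c$ and neither is $c^{-1}$, and in $r_i^{-1}$ the reverse holds. So this subword occurs at only one place.

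The interior of a piece therefore contains at most one marker. Consecutive markers are separated by $4j+3$ syllables, so a piece of $r_i^{\pm1}$ has at most $8(100i+100)+9\leq1609\,i$ syllables. Since $r_i$ has more than $40000\,i$ syllables, the condition $C'(1/6)$ holds. Thus $G$ embeds in the quotient by the $r_i$.
\end{proof}

The next lemma is needed only for Theorem~C. It is a form of Rabin's construction.

\begin{lemma}\label{lem:rabin}
There are words $p(w,g)$ and $q(w,g)$, with $p(1,g)=1$ and $q(1,g)=g$, such that for every group $L$ and all nontrivial $x,w\in L$, the group $L$ embeds in
\[
\langle\, L,g\mid x=p(w,g),\ \ q(w,g)=1\,\rangle .
\]
\end{lemma}

\begin{proof}
Choose nonzero integers $d_0,\dots,d_{20},m_1,\dots,m_{20}$ with pairwise distinct absolute values, such that $\sum d_i=0$ and $\sum m_i=1$. Put
\[
p=g^{d_0}wg^{d_1}\cdots wg^{d_{20}},\qquad q=wg^{m_1}\cdots wg^{m_{20}}.
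\]
In $L*\langle g\rangle$, the relators $x^{-1}p$ and $q$ have at least $40$ syllables. Each $g$-syllable occurs only once in these relators and their inverses, so it cannot lie in the interior of a piece. Hence a piece has at most three syllables, and $C'(1/6)$ holds.
\end{proof}

\subsection{Central extensions}

A group $S$ is \emph{acyclic} if $H_i(S;\Z)=0$ for all $i\geq1$. Baumslag, Dyer and Miller proved that every finitely presented group embeds in a finitely presented acyclic group \cite{BDM83}.

\begin{lemma}\label{lem:lift}
Let $A\to H$ be a surjective homomorphism with central kernel. Every acyclic subgroup of $H$ embeds in $A$.
\end{lemma}

\begin{proof}
Let $C$ be the kernel and let $S\leq H$ be acyclic. The preimage of $S$ is a central extension of $S$ by $C$. The universal coefficient theorem gives $H^2(S;C)=0$, so this extension splits.
\end{proof}

\section{Halving the number of relators}

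A \emph{marked presentation of length $k$} is a finite presentation
\[
\Pp=\langle\, c,x_1,\dots,x_n\mid c^4,R_1,\dots,R_k\,\rangle
\]
with a distinguished generator $c$. The relator $c^4$ is not counted in the length. We write $G(\Pp)$ for the group presented.

We call $\Pp$ \emph{sound} if $c$ has order four in $G(\Pp)$, and \emph{degenerate} if $c=1$ in $G(\Pp)$. Theorems~A and~B use only sound presentations. The degenerate case is carried along for Theorem~C.

\subsection{Symmetric presentations}

Given words $\rho_1,\dots,\rho_k$ in $b,b'$, put
\[
H(\rho_1,\dots,\rho_k)=\langle\, b,b'\mid b^4,\ b'^4,\ \rho_i(b,b'),\ \rho_i(b',b)\ \ (1\leq i\leq k)\,\rangle .
\]
This group has an automorphism $x\mapsto x^*$ that interchanges $b$ and $b'$.

The group does not change if we replace $\rho_i$ by $\rho_i\rho_j$ with $j\neq i$, or multiply $\rho_i$ by a power of $b^4$. If the group is trivial, then some $\rho_i$ is odd, since otherwise the group would map onto $\Z/2$.

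\begin{proposition}\label{prop:sym}
Let $\Pp$ be a marked presentation as above, and let $w_1,\dots,w_n$ be the words of Lemma~\ref{lem:words}. Put
\[
\rho_i=R_i(b,w_1,\dots,w_n),\qquad H=H(\rho_1,\dots,\rho_k).
\]
\begin{enumerate}
\item If $\Pp$ is sound, then $G(\Pp)$ embeds in $H$, and $b$ has order four in $H$.
\item If $\Pp$ is degenerate, then $H$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
The assignments $c\mapsto b$ and $x_i\mapsto w_i(b,b')$ define a homomorphism $\varphi\colon G(\Pp)\to H$. If $c=1$, then $b=1$, and so $b'=b^*=1$. This proves (ii).

Suppose that $\Pp$ is sound. By Lemma~\ref{lem:words}, $G(\Pp)$ lies in a group $\widehat G$ containing an element $s$ with $s^2=1$ and $w_i(c,c^s)=x_i$. In $\widehat G$ we have
\[
\rho_i(c,c^s)=R_i(c,x_1,\dots,x_n)=1.
\]
Conjugating by $s$ gives $\rho_i(c^s,c)=1$. So $b\mapsto c$ and $b'\mapsto c^s$ define a homomorphism $H\to\widehat G$. Its composite with $\varphi$ is the inclusion of $G(\Pp)$ in $\widehat G$. Hence $\varphi$ is injective.
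\end{proof}

\subsection{Two commuting copies}

Throughout this subsection, $a$ and $t$ are elements of a group satisfying
\begin{equation}\label{eq:frame}
[a,a^t]=1,\qquad [a,t^4]=1.
\end{equation}
Put
\[
a_i=a^{t^i},\qquad A=\langle a_0,a_2\rangle,\qquad B=\langle a_1,a_3\rangle .
\]
Then $a_{i+4}=a_i$, and $a_i$ commutes with $a_{i+1}$ for every $i$. So $A$ and $B$ commute elementwise. Conjugation by $t$ interchanges $A$ and $B$, and conjugation by $t^2$ interchanges $a_0$ and $a_2$.

\begin{lemma}\label{lem:split}
Let $\rho$ and $\sigma$ be words in two letters. If $\rho(a_0,a_2)\,\sigma(a_1,a_3)$ is central in $\langle a,t\rangle$, then $\rho(a_0,a_2)$ and $\sigma(a_0,a_2)$ both lie in $Z(A)$.
\end{lemma}

\begin{proof}
Call the product $z$. The element $\rho(a_0,a_2)=z\,\sigma(a_1,a_3)^{-1}$ lies in $A$ and commutes with $A$. In the same way, $\sigma(a_1,a_3)$ lies in $Z(B)$. Its conjugate by $t^{-1}$ is $\sigma(a_0,a_2)$, which therefore lies in $Z(A)$.
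\end{proof}

To see that such relations impose nothing more than intended, we use the following group. For $H=H(\rho_1,\dots,\rho_k)$, define
\[
M(H)=(H\times H)\rtimes\langle\tau\mid\tau^4\rangle,\qquad (x,y)^\tau=(y^*,x).
\]
This is well defined, because $\tau^2$ acts by $(x,y)\mapsto(x^*,y^*)$. Under the assignment
\begin{equation}\label{eq:model}
a\longmapsto(b,1),\qquad t\longmapsto\tau,
\end{equation}
the elements $a_0,a_1,a_2,a_3$ go to $(b,1),(1,b),(b',1),(1,b')$. Hence all the words
\begin{equation}\label{eq:killed}
a^4,\qquad t^4,\qquad [a,a^t],\qquad \rho_i(a_0,a_2),\qquad \rho_i(a_1,a_3)
\end{equation}
become trivial in $M(H)$.

\begin{lemma}\label{lem:central}
Let $H=H(\rho_1,\dots,\rho_k)$. Suppose that $a^4$ and all the elements $\rho_i(a_0,a_2)$ lie in $Z(A)$.
\begin{enumerate}
\item If \eqref{eq:model} defines a homomorphism $\langle a,t\rangle\to M(H)$, then $A$ is a central extension of $H$. In particular, every acyclic subgroup of $H$ embeds in $A$.
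\item If $H$ is trivial, then $AB$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating by $t^2$, we see that $a_2^4$ and the elements $\rho_i(a_2,a_0)$ also lie in $Z(A)$. So every defining relator of $H$, evaluated at $(a_0,a_2)$, is central in $A$.

In case (i), the homomorphism restricts to a surjection $A\to H$ with $a_0\mapsto b$ and $a_2\mapsto b'$. Its kernel is normally generated by these central elements, so it is central. Now apply Lemma~\ref{lem:lift}.

In case (ii), $A/Z(A)$ is a quotient of $H$, so $A$ is abelian. Then $B=A^t$ is abelian too, and it commutes with $A$.
\end{proof}

When $AB$ is abelian, we write it additively. It is then a module over $\Z[T]/(T^4-1)$ generated by $a$, where $T$ acts as conjugation by $t$. In this notation
\begin{equation}\label{eq:poly}
\rho(a_0,a_2)\,\sigma(a_1,a_3)=f(T)\,a
\end{equation}
for a polynomial $f$ with $f(1)=e(\rho)+e(\sigma)$.

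\begin{lemma}\label{lem:unit}
Let $y$ be an element of a module over $\Z[T]/(T^4-1)$. Suppose that $4y=0$ and $f(T)y=0$, where $f(1)$ is odd. Then $y=0$.
\end{lemma}

\begin{proof}
We have $(T-1)^4\equiv T^4-1\pmod2$. So the ideal $(2,T-1)$ of the ring $(\Z/4)[T]/(T^4-1)$ is nilpotent. Since $f\equiv1$ modulo this ideal, $f$ is a unit of that ring.
\end{proof}

\subsection{One round}

\begin{theorem}\label{thm:halve}
From a marked presentation $\Pp$ of length $k$, one can compute a marked presentation $\Pp'$ of length $\lceil k/2\rceil+1$ with the following properties.
\begin{enumerate}
\item If $\Pp$ is sound, then $\Pp'$ is sound, and every acyclic subgroup of $G(\Pp)$ embeds in $G(\Pp')$.
\item If $\Pp$ is degenerate, then $\Pp'$ is degenerate.
\item The first relator of $\Pp'$ after the torsion relator is a commutator, and $G(\Pp')$ is infinite.
\end{enumerate}
\end{theorem}

\begin{proof}
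Adding a trivial relator if necessary, assume that $k=2\ell$. Form $H=H(\rho_1,\dots,\rho_{2\ell})$ as in Proposition~\ref{prop:sym}. If several of the $\rho_i$ are odd, multiply all but one of them by the remaining one. Now at most one $\rho_i$ is odd. With $a_i=a^{t^i}$, put
\[
P_j=\rho_{2j-1}(a_0,a_2)\,\rho_{2j}(a_1,a_3)\qquad(1\leq j\leq\ell),
\]
and let
\[
\Gamma=\langle\, a,t\mid a^4,\ t^4,\ [a,a^t],\ P_1,\dots,P_\ell\,\rangle .
\]
The relations \eqref{eq:frame} hold in $\Gamma$. By Lemma~\ref{lem:split}, every $\rho_i(a_0,a_2)$ lies in $Z(A)$. By \eqref{eq:killed}, the assignment \eqref{eq:model} defines a homomorphism $\Gamma\to M(H)$. So Lemma~\ref{lem:central} applies.

Adjoin a generator $x$ and the relation $a=t^x$, and use this relation to eliminate $a$. The relator $a^4$ is now a consequence of $t^4$. We obtain
\[
\Pp'=\langle\, t,x\mid t^4,\ [a,a^t],\ P_1,\dots,P_\ell\,\rangle,
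\]
where $a$ abbreviates $t^x$. This is a marked presentation of length $\ell+1$ with distinguished generator $t$. The exponent sum of $x$ maps $G(\Pp')$ onto $\Z$, so (iii) holds.

Suppose that $\Pp$ is sound. Then $b$ has order four in $H$. Looking at their images in $M(H)$, we see that $a$ and $t$ both have order exactly four in $\Gamma$. Hence $G(\Pp')$ is an HNN extension of $\Gamma$, and $\Gamma$ embeds in it. In particular, $\Pp'$ is sound. An acyclic subgroup of $G(\Pp)$ embeds in $H$ by Proposition~\ref{prop:sym}, and then in $A\leq\Gamma$ by Lemma~\ref{lem:central}. This proves (i).

Suppose that $\Pp$ is degenerate. Then $H$ is trivial, so exactly one $\rho_i$ is odd, and $AB$ is abelian. By \eqref{eq:poly}, the relator $P_j$ containing the odd word gives $f(T)a=0$ with $f(1)$ odd. Also $4a=0$. Lemma~\ref{lem:unit} shows that $a$ is trivial in $\Gamma$. Since $t$ is conjugate to $a$ in $G(\Pp')$, it is trivial there. This proves (ii).
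\end{proof}

\section{The word problem for three-relator groups}

Theorem~\ref{thm:halve} brings any marked presentation down to length three, which means four relators in all. We now remove one more.

\begin{theorem}\label{thm:three}
From a marked presentation $\Pp$, one can compute words $u,v$ in $a,t$ such that the group
\[
\Gamma=\langle\, a,t\mid [a,a^t]=1,\ \ t^4=u,\ \ v=1\,\rangle
\]
has the following properties.
\begin{enumerate}
\item If $\Pp$ is sound, then every acyclic subgroup of $G(\Pp)$ embeds in $\Gamma$. Moreover, $\Gamma$ is infinite, and $a$ and $t$ are nontrivial in $\Gamma$.
\item If $\Pp$ is degenerate, then $a=1$ in $\Gamma$, and $\Gamma$ is cyclic of order four.
\end{enumerate}
\end{theorem}

\begin{proof}
Add trivial relators so that $\Pp$ has length at least four. For $k\geq4$ we have $3\leq\lceil k/2\rceil+1<k$. So one or more applications of Theorem~\ref{thm:halve} produce a marked presentation of length exactly three. We may replace $\Pp$ by this presentation. Its relator $R_1$ is a commutator, and its group is infinite.

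Form $H=H(\rho_1,\rho_2,\rho_3)$ as in Proposition~\ref{prop:sym}. The word $\rho_1$ is a commutator. If $\rho_2$ and $\rho_3$ are both odd, replace $\rho_2$ by $\rho_2\rho_3$. Then multiply $\rho_2$ by a power of $b^4$ so that
\begin{equation}\label{eq:normal}
e(\rho_2)+e(\rho_3)\in\{-1,0,1,2\}.
\end{equation}
With $a_i=a^{t^i}$ for $i\in\Z$, define
\[
u=a^4\,\rho_1(a_1,a_{-1}),\qquad v=\rho_2(a_0,a_2)\,\rho_3(a_1,a_3).
\]

We first derive \eqref{eq:frame} in $\Gamma$. The first relation says that $a$ commutes with $a_1$. Its conjugate by $t^{-1}$ says that $a$ commutes with $a_{-1}$. So $a$ commutes with $u$. The second relation now shows that $a$ commutes with $t^4$. Hence \eqref{eq:frame} holds, $t^4$ is central in $\Gamma$, and $a_{-1}=a_3$.

The second relation therefore reads
\[
a_0^4\,\rho_1(a_1,a_3)=t^4\in Z(\Gamma).
\]
By Lemma~\ref{lem:split}, both $a^4$ and $\rho_1(a_0,a_2)$ lie in $Z(A)$. The same lemma, applied to $v=1$, shows that $\rho_2(a_0,a_2)$ and $\rho_3(a_0,a_2)$ lie in $Z(A)$.

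In the other direction, \eqref{eq:killed} shows that $[a,a^t]$, $t^4$, $u$ and $v$ all become trivial in $M(H)$. So \eqref{eq:model} defines a homomorphism $\Gamma\to M(H)$. By Lemma~\ref{lem:central}, $A$ is a central extension of $H$.

Suppose that $\Pp$ is sound. Then $G(\Pp)$ embeds in $H$, so its acyclic subgroups embed in $A$. Since $H$ is infinite, so is $\Gamma$. The images of $a$ and $t$ in $M(H)$ are nontrivial. This proves (i).

Suppose that $\Pp$ is degenerate. Then $H$ is trivial and $AB$ is abelian. As $\rho_1$ is a commutator, the second relation becomes $t^4=a^4$. So $a^4$ commutes with $t$, which in module notation says that
\[
4\,(T-1)a=0.
\]
Since $H$ is trivial, exactly one of $\rho_2$ and $\rho_3$ is odd. By \eqref{eq:poly} and \eqref{eq:normal}, the third relation gives $f(T)a=0$ with $f(1)=\pm1$.

Lemma~\ref{lem:unit}, applied to $y=(T-1)a$, gives $Ta=a$. Then $0=f(T)a=f(1)a=\pm a$. So $a$ is trivial in $\Gamma$, and the presentation reduces to $\langle t\mid t^4\rangle$. This proves (ii).
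\end{proof}

\begin{proof}[Proof of Theorem A]
Let $P$ be finitely presented. Embed $P$ in a finitely presented acyclic group $S$. Adding a generator $c$ and the relator $c^4$ to a finite presentation of $S$ gives a sound marked presentation of $(\Z/4)*S$. By Theorem~\ref{thm:three}(i), $S$ embeds in a group of the required form, and hence so does $P$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Theorem~A to Higman's finitely presented group containing all finitely generated recursively presented groups \cite{Hig61}. The resulting three-relator group contains a finitely presented group with undecidable word problem \cite{Nov55,Boo59}. Decidability of the word problem passes to finitely generated subgroups, so its own word problem is undecidable.
\end{proof}

\begin{remark}
The method stops at three for a visible reason. The relator $[a,a^t]$ carries no information about the given group, and the relation $t^4=u$ carries only the torsion relation and one other. Without the relation $v=1$, the last round would encode a marked presentation of length one, which is again a two-relator presentation.
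\end{remark}

\section{Some consequences for decision problems}

\subsection{Finiteness and triviality}

\begin{proof}[Proof of Theorem C]
Fix a finitely presented group $U$ with undecidable word problem, and let $p,q$ be the words of Lemma~\ref{lem:rabin}. For a word $w$ in the generators of $U$, form the marked presentation
\[
\Pp_w=\langle\, U,c,g\mid c^4,\ \ c=p(w,g),\ \ q(w,g)=1\,\rangle ,
\]
in which the relators of $U$ are understood to be included.

If $w=1$ in $U$, then $c=1$, so $\Pp_w$ is degenerate. If $w\neq1$, then Lemma~\ref{lem:rabin} shows that $U*\langle c\mid c^4\rangle$ embeds in $G(\Pp_w)$, so $\Pp_w$ is sound.

Let $\Gamma_w$ be the three-relator group computed from $\Pp_w$ in Theorem~\ref{thm:three}. It is cyclic of order four if $w=1$, and infinite otherwise. This proves (i).

For (ii), take a new generator $h$ and put
\[
Q_w=\langle\,\Gamma_w,h\mid t=p(a,h),\ \ q(a,h)=1\,\rangle .
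\]
Eliminating $t$ leaves a presentation with the two generators $a,h$ and four relators. If $w=1$, then $a=1$, and the two new relations give $t=h=1$. So $Q_w$ is trivial. If $w\neq1$, then $a$ and $t$ are nontrivial in $\Gamma_w$, and Lemma~\ref{lem:rabin} shows that the infinite group $\Gamma_w$ embeds in $Q_w$.
\end{proof}

\subsection{Equations between homomorphisms and matrix orbits}

In the Post Correspondence Problem of \cite{Car26}, the two homomorphisms are part of the input. If a constant is allowed in the equation, then Theorem~B and Mihailova's construction \cite{Mih58} give one fixed pair of small rank. As in \cite{Car26}, we write homomorphisms on the right here.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item There are homomorphisms $g,h\colon F_5\to F_2$ for which no algorithm decides, given $w\in F_2$, whether some $x\in F_5$ satisfies $xh=(xg)\,w$.
\item There are a five-generator subgroup of $\SL_4(\Z)$ and a vector in $\Z^4$ whose orbit under this subgroup is not a recursive set.
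\end{enumerate}
\end{corollary}

\begin{proof}
Let $\langle a,t\mid r_1,r_2,r_3\rangle$ have undecidable word problem, and let $N$ be the normal closure of the $r_i$ in $F_2=F(a,t)$. Let $y_1,\dots,y_5$ be a basis of $F_5$. Both $g$ and $h$ send $y_1$ to $a$ and $y_2$ to $t$. For $1\leq i\leq3$, put $y_{2+i}\,g=1$ and $y_{2+i}\,h=r_i$.

The two maps agree modulo $N$, so $(xg)^{-1}(xh)\in N$ for every $x$. Conversely, every element of $N$ has the form $xh$, where $x$ is a product of conjugates of the $y_{2+i}^{\pm1}$, and then $xg=1$. So the equation in (i) has a solution exactly when $w\in N$.

For (ii), we use the action on matrices from \cite[Section~6]{Car26}. Regard $F_2$ as a subgroup of $\SL_2(\Z)$, and let $x\in F_5$ act on $M_2(\Z)\cong\Z^4$ by
\[
X\longmapsto(xg)^{-1}X\,(xh).
\]
These maps have determinant one, and the orbit of the identity matrix is $N$.
\end{proof}

\section{Application to \texorpdfstring{$4$}{4}-manifolds}

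We follow Markov's strategy \cite{Mar58}, and use Freedman's theorem to identify the manifold. That theorem says that two closed simply connected smooth $4$-manifolds with isomorphic intersection forms are homeomorphic \cite{Fre82}. It applies to PL $4$-manifolds, since they can be smoothed.

\begin{proof}[Proof of Theorem D]
Take the presentation of $Q_w$ from the proof of Theorem~C and add $k-2$ trivial relators. Its presentation complex $K_w$ has one vertex, two edges and $k+2$ faces, so $\chi(K_w)=k+1$.

Triangulate $K_w$ and embed it in $\R^5$, with rational vertices in general position. Let $W_w$ be a regular neighbourhood of the image, and put $M_w=\partial W_w$. This is a closed connected PL $4$-manifold, and a triangulation of it can be computed from $w$.

Since $K_w$ has codimension three in $W_w$, we have $\pi_1(M_w)\cong Q_w$. Since $W_w$ has odd dimension,
\[
\chi(M_w)=2\chi(W_w)=2k+2.
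\]
The manifold $M_w$ is a two-sided hypersurface in $\R^5$, so it is orientable and its second Stiefel--Whitney class vanishes. Its signature is zero, because it bounds $W_w$.

If $w\neq1$, then $M_w$ is not simply connected, so it is not homeomorphic to $\#_k(S^2\times S^2)$.

If $w=1$, then $M_w$ is simply connected. Its intersection form is even and unimodular, of rank $2k$ and signature zero. Such a form is a sum of $k$ hyperbolic planes. By Freedman's theorem, $M_w$ is homeomorphic to $\#_k(S^2\times S^2)$.

An algorithm recognizing this manifold would therefore solve the word problem in $U$.
\end{proof}

\end{document}
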